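\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint,enumitem,lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Vg}{V_{\! g}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sr}{\Sigma_{\mathrm{reg}}}
\newcommand{\Ss}{\Sigma_{\mathrm{sing}}}
\newcommand{\nS}{\nabla^{\Sigma}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title[The Bombieri--Giusti inequality under a Ricci lower bound]{The Bombieri--Giusti inequality on area-minimizing boundaries: \\ Ricci lower bounds and arbitrary volume growth}
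\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Neumann--Poincar\'e inequality of Bombieri and Giusti holds on every area-minimizing boundary in a Riemannian manifold with Ricci curvature bounded from below. The boundary may be singular, and nothing is assumed on the sectional curvature or on the volume of balls. We deduce a Harnack inequality and the equivalence of the intrinsic and extrinsic distances. Under non-negative Ricci curvature, these results hold at all scales with dimensional constants. Examples show that neither the curvature assumption nor the minimizing property can be dispensed with.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let~$\Sigma=\partial E$ be an area-minimizing boundary in a Riemannian manifold~$(M,g)$ of dimension~$n+1\geq3$, and let~$\mu$ be its area measure. We are concerned with the inequality
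\begin{equation}
\label{eq:BG}
\inf_{m\in\R}\left(\fint_{B_r}|f-m|^{\frac{n}{n-1}}\,d\mu\right)^{\!\frac{n-1}{n}}\leq C\,r\fint_{B_{\Lambda r}}|\nS f|\,d\mu ,
\end{equation}
where~$B_r$ is a geodesic ball of~$M$ centered on~$\Sigma$ and~$\nS$ is the tangential gradient. It says that~$\Sigma$ cannot be divided into two large pieces by a small cut, and it is the ingredient needed to run the De Giorgi--Nash--Moser theory on~$\Sigma$.

In the Euclidean space, \eqref{eq:BG} was proved by Bombieri \& Giusti~\cite{bg}, with~$C$ and~$\Lambda$ depending only on~$n$. They deduced a Harnack inequality on~$\Sigma$, the connectedness of entire minimizing boundaries, and a polynomial gradient bound for entire minimal graphs. Their Harnack inequality was later a main tool in the strict maximum principle of Simon~\cite{simon-smp}.

In the Riemannian setting, the inequality remains true on small balls when the geometry is bounded -- see, for instance, the appendix of He, Shi \& Yu~\cite{hsy}. It is natural to ask whether a lower bound on the Ricci curvature is enough, as it is for the Poincar\'e inequality on~$M$ itself by the work of Buser~\cite{buser}. Minimizing boundaries under such a bound have been studied by Ding~\cite{ding-crelle} and by Mondino \& Semola~\cite{ms}, among others. The difficulty is that no monotonicity formula is available for~$\Sigma$, and that~$\Sigma$ inherits no curvature bound.

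To our knowledge, the best results on this question are due to Ding~\cite{ding}, who used Cheeger--Colding theory to obtain~\eqref{eq:BG} in two cases. In the first,~$\Sigma$ is a minimal graph in a product, and the constants depend on a lower bound for the volume of a unit ball. In the second,~$\Sigma$ is a general minimizer, but the ambient ball is almost Euclidean, in the sense that
\begin{equation}
\label{eq:ding}
\Ric\geq-n\varepsilon^2 \quad\text{in } B_2 \qquad\text{and}\qquad \Vg(B_1)\geq(1-\varepsilon)\,\omega_{n+1}
\end{equation}
for a small~$\varepsilon=\varepsilon(n)$. Colombo, Gama, Mari \& Rigoli~\cite{cgmr} have pointed out that the volume assumption is essential to this method.

More is known on Sobolev inequalities for compactly supported functions, starting from Michael \& Simon~\cite{michael-simon}. We mention the results of Brendle~\cite{brendle} under non-negative sectional curvature, of Kwong, Lee \& Ricci~\cite{klr} under non-negative intermediate Ricci curvature, and the recent~$L^2$ inequality of Deng~\cite{deng} under non-negative Ricci curvature. Inequalities of this type hold on a pair of parallel hyperplanes, where~\eqref{eq:BG} is false, so they do not answer the question above.

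In this paper we answer it affirmatively, for all minimizing boundaries and with no assumption on the volume. One step of our proof resembles the~$P$-function argument that Ciraolo, Farina \& Gatti~\cite{cfg} devised for the Liouville equation on surfaces.

\subsection{Main results}

We begin with some notation. Throughout,~$(M,g)$ is a complete, connected, boundaryless manifold of dimension~$n+1\geq3$, with distance~$d$ and volume measure~$\Vg$. Given an origin~$o\in M$, we write~$B_R\coloneqq B_R(o)$,~$V(y,R)\coloneqq\Vg(B_R(y))$, $V(R)\coloneqq V(o,R)$ and, as in~\cite{cfg},
\begin{equation*}
q(R)\coloneqq\frac{R^2}{V(R)}.
\end{equation*}
A set~$E$ of locally finite perimeter \textit{minimizes the perimeter} in an open set~$O$ if $\mathrm{Per}(E;U)\leq\mathrm{Per}(E';U)$ whenever~$U$ is open and~$E\triangle E'\Subset U\Subset O$. We denote by~$\mu$ the perimeter measure of~$E$, by~$\Sigma$ its support in~$O$, and by~$\Sr$ and~$\Ss$ the regular and singular parts of~$\Sigma$. Our standing assumption on the pair~$(o,R)$ is
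\begin{equation}
\label{eq:H}
\tag{H}
\Ric\geq-\frac{n}{R^2} \ \text{ in } B_R, \qquad E \text{ minimizes the perimeter in } B_R, \qquad o\in\Sigma.
\end{equation}
Thus, if~$\Ric\geq-n\kappa^2$, the curvature condition holds for all~$R\leq1/\kappa$.

\begin{theorem}
\label{th:main}
There exist~$\Lambda>1$ and~$C>0$, depending only on~$n$, with the following property. If~\eqref{eq:H} holds, then every locally Lipschitz function~$f$ on~$\Sr\cap B_R$ satisfies
\begin{equation}
\label{eq:main}
\inf_{m\in\R}\left(\fint_{B_{R/\Lambda}}|f-m|^{\frac{n}{n-1}}\,d\mu\right)^{\!\frac{n-1}{n}}\leq C\,q(R)\int_{B_R}|\nS f|\,d\mu .
\end{equation}
\end{theorem}

Since~$\mu(B_r)$ is comparable to~$V(r)/r$ for~$r\leq R/10$, Theorem~\ref{th:main} gives~\eqref{eq:BG} with dimensional constants whenever~$\Lambda r\leq R/10$. It therefore removes from the results of~\cite{ding} the graphical structure, the lower volume bound, and condition~\eqref{eq:ding}. As far as we know, the statement is new even for manifolds with~$\Ric\geq0$ and Euclidean volume growth.

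The Harnack inequality extends to the same generality.

\begin{theorem}
\label{th:harnack}
There exist~$\Lambda_1>1$ and~$C>0$, depending only on~$n$, with the following property. Assume~\eqref{eq:H}, set~$r\coloneqq R/\Lambda_1$, and let~$u\in C^2(\Sr\cap B_R)$ be positive with~$\Delta_\Sigma u\leq0$. Then,
\begin{equation}
\label{eq:wh}
\fint_{B_r}u\,d\mu\leq C\inf_{\Sr\cap B_r}u .
\end{equation}
If, in addition,~$u$ is bounded and~$\Delta_\Sigma u=0$, then~$\sup_{\Sr\cap B_r}u\leq C\inf_{\Sr\cap B_r}u$.
\end{theorem}

We now list some consequences. The first is a chord-arc estimate.

\begin{corollary}
\label{cor:chord}
There exist~$\Lambda_2>1$ and~$C>0$, depending only on~$n$, such that, if~\eqref{eq:H} holds, any two points~$y,z\in\Sr\cap B_{R/\Lambda_2}$ are joined by a curve in~$\Sr\cap B_R$ of length at most~$C\,d(y,z)$.
\end{corollary}

When~$\Ric\geq0$ all scales are admissible, and the potential theory of an entire minimizer is governed by the volume growth of~$M$.

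\begin{corollary}
\label{cor:global}
Suppose that~$\Ric\geq0$ and that~$E$ minimizes the perimeter in~$M$, with~$o\in\Sigma$. Then, the following hold with~$C=C(n)$.
\begin{enumerate}[leftmargin=*,label=$(\roman*)$]
\item $\Sr$ is connected and its intrinsic distance satisfies~$d\leq d_\Sigma\leq Cd$.
\item A non-negative harmonic function on~$\Sr$ which is bounded on bounded sets is constant.
\item If~$\Ss=\varnothing$, which is always the case for~$n\leq6$, the heat kernel of~$\Sigma$ satisfies
\begin{equation*}
\frac{\sqrt t}{C\,V(x,\sqrt t)}\,e^{-\frac{Cd(x,y)^2}{t}}\leq H_t(x,y)\leq\frac{C\sqrt t}{V(x,\sqrt t)}\,e^{-\frac{d(x,y)^2}{Ct}}\quad\text{for } x,y\in\Sigma,\ t>0.
\end{equation*}
In particular,~$\Sigma$ is parabolic if and only if~$\int_1^{+\infty}q(t)\,dt=+\infty$.
\end{enumerate}
\end{corollary}

The last consequence is the polynomial bound of~\cite{bg} for entire minimal graphs, which was extended in~\cite{ding} to manifolds with Euclidean volume growth.

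\begin{corollary}
\label{cor:graph}
Let~$N$ be a complete, connected~$n$-manifold with~$\Ric\geq0$, and let~$V_N(R)$ be the volume of the ball~$B^N_R(x_0)$. Let~$u\in C^\infty(N)$ solve the minimal surface equation, and set~$h_R\coloneqq\sup_{B_R^N(x_0)}|u-u(x_0)|$. Then, with~$C=C(n)$,
\begin{equation*}
\sup_{B^N_R(x_0)}|\nabla u|\leq C\,\frac{V_N(R+h_R)}{V_N(R)}\leq C\left(1+\frac{h_R}{R}\right)^{\!n}\quad\text{for every } R>0.
\end{equation*}
\end{corollary}

Let us describe the proof of Theorem~\ref{th:main}, beginning with an analogy. In~\cite{cfg}, the Bochner formula gives a differential inequality for a~$P$-function, while testing the equation with a cut-off bounds the mean of~$P$ in terms of a doubling constant. The key idea there is to work with a concave function of~$P$, namely~$\log P$. This function still satisfies the differential inequality, and its powers are controlled by the mean of~$P$, whatever the volume growth.

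Here there is no equation to begin with, so we introduce one. Given~$f\colon\Sigma\to[0,1]$, we extend it approximately to each side of~$\Sigma$ by solving
\begin{equation*}
\dv Z=0,\qquad \langle Z,\nu\rangle=\beta\,(f-\varphi)\ \text{ on }\Sigma,\qquad Z\approx Q(P)^{p-1}\frac{\nabla\varphi}{P},\qquad P=\sqrt{1+|\nabla\varphi|^2},
\end{equation*}
where~$p>n+1$ and~$Q$ is a concave function comparable to~$\min\{P,K\}$. Because~$Q$ is bounded, the boundary terms in the Bochner formula for~$Z$ are controlled by the~$L^1$ norm of~$\nS f$ and by the stability inequality. Testing the equation with a cut-off then gives an estimate that is independent of~$K$. As~$p>n+1$, this forces~$f$ to be almost constant on a small ball whenever~$\nS f$ is small in~$L^1$. A covering argument, in the spirit of the boxing inequality of Gustin~\cite{gustin}, concludes the proof.

The use of the formula of Reilly~\cite{reilly} to pass from an ambient Ricci bound to a minimal hypersurface goes back to Choi \& Wang~\cite{cw}, who applied it to harmonic extensions. Its use for the stress field of a quasilinear equation appears in Cianchi \& Maz'ya~\cite{cm}. Once Theorem~\ref{th:main} is known, the other statements follow by established arguments.

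\subsection{Structure of the paper}

Section~\ref{sec:prel} collects the properties of minimizing boundaries that we need. The nonlinear extension is constructed and estimated in Section~\ref{sec:robin}, and the results stated above are proved in Section~\ref{sec:proof}. Section~\ref{sec:ex} shows by examples that the assumptions of Theorem~\ref{th:main} are needed.

\section{Some preliminary facts}
\label{sec:prel}

From now on,~$C$ denotes a positive constant that depends only on~$n$ and may change from line to line. If~\eqref{eq:H} holds for~$(o,R)$, then it also holds for~$(y,s)$ whenever~$y\in\Sigma$ and~$d(o,y)+s\leq R$. Hence, it suffices to state the estimates below for balls centered at~$o$.

Assume~\eqref{eq:H}. The Bishop--Gromov theorem gives
\begin{equation}
\label{eq:bishop}
V(t)\leq C\,(t/s)^{n+1}\,V(s)\quad\text{for } 0<s\leq t\leq R.
\end{equation}
Moreover, by~\cite{buser,msc}, for~$r\leq R/10$ and~$w\in BV(B_r)$ with mean value~$\bar w$ we have
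\begin{equation}
\label{eq:ambient}
\left(\fint_{B_r}|w-\bar w|^{\frac{n+1}{n}}\,d\Vg\right)^{\!\frac{n}{n+1}}\leq\frac{Cr}{V(r)}\,|Dw|(B_r).
\end{equation}

We also use the classical regularity theory, for which we refer to~\cite{simon-gmt}. The set~$B_R\setminus\Sigma$ is the disjoint union of two open sets~$\Omega_+$ and~$\Omega_-$, which agree almost everywhere in~$B_R$ with~$E$ and with its complement. Both minimize the perimeter and have boundary~$\Sigma$ in~$B_R$. The set~$\Sr$ is a smooth embedded minimal hypersurface, with~$\Omega_+$ on one side and~$\Omega_-$ on the other, and~$\mu$ is its area measure. The set~$\Ss$ is relatively closed, is empty for~$n\leq6$, and otherwise has Hausdorff dimension at most~$n-7$. Finally, if~$\nu$ is a unit normal and~$A$ is the second fundamental form, we have the stability inequality
\begin{equation}
\label{eq:stab}
\int\left(|A|^2+\Ric(\nu,\nu)\right)h^2\,d\mu\leq\int|\nS h|^2\,d\mu\quad\text{for } h\in C_c^{0,1}(\Sr).
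\end{equation}

The next lemma is known -- see~\cite{ding-crelle,kkls} for the density estimates. We include the short proof to display the dependence of the constants.

\begin{lemma}
\label{lem:trace}
Assume~\eqref{eq:H}, and let~$\Omega\in\{\Omega_+,\Omega_-\}$ and~$r\leq R/10$. Then,
\begin{gather}
\label{eq:trace}
\int|h|\,d\mu\leq\int_\Omega|\nabla h|\,d\Vg\quad\text{for } h\in C^{0,1}_c(B_R),\\
\label{eq:sob}
\left(\frac{1}{V(r)}\int_\Omega|h|^{\frac{n+1}{n}}\,d\Vg\right)^{\!\frac{n}{n+1}}\leq\frac{C}{V(r)}\int_\Omega\left(r|\nabla h|+|h|\right)d\Vg\quad\text{for } h\in C^{0,1}_c(B_r),\\
\label{eq:dens}
\frac{V(r)}{Cr}\leq\mu(B_r)\leq\frac{C\,V(r)}{r}.
\end{gather}
\end{lemma}
\begin{proof}
For~\eqref{eq:trace}, we may suppose that~$0\leq h\leq1$. Let~$U\Subset B_R$ be an open set containing~$\supp h$, and let~$w\coloneqq(1-h)\mathbf 1_\Omega$. The sets~$\{w>t\}$, with~$t\in(0,1)$, are competitors for~$\Omega$, so the coarea formula yields
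\begin{equation*}
\mu(U)\leq|Dw|(U)=\int_U(1-h)\,d\mu+\int_\Omega|\nabla h|\,d\Vg .
\end{equation*}
This is~\eqref{eq:trace}. It follows that the total variation of~$h\mathbf 1_\Omega$ is at most~$2\int_\Omega|\nabla h|\,d\Vg$, and~\eqref{eq:ambient} then gives~\eqref{eq:sob}.

The upper bound in~\eqref{eq:dens} follows from~\eqref{eq:bishop} and from~\eqref{eq:trace}, applied to a cut-off function between~$B_r$ and~$B_{2r}$. For the lower bound, set~$v(s)\coloneqq\Vg(\Omega\cap B_s)/V(r)>0$. Letting~$h$ approach~$\mathbf 1_{B_s}$ in~\eqref{eq:sob}, we find~$v^{\frac{n}{n+1}}\leq C(rv'+v)$ almost everywhere in~$(0,r)$. Either~$v(r)\geq1/C$, or the last term can be absorbed. In the second case~$(v^{\frac1{n+1}})'\geq1/(Cr)$, and again~$v(r)\geq1/C$. This holds for both choices of~$\Omega$, so~\eqref{eq:ambient} with~$w=\mathbf 1_E$ gives the lower bound.
\end{proof}

The singular set will be removed by means of the following cut-off functions.

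\begin{lemma}
\label{lem:cutoff}
Assume~\eqref{eq:H}. For every~$\rho<R$ and~$\varepsilon>0$, there exists a Lipschitz function~$\chi\colon M\to[0,1]$ which vanishes in a neighborhood of~$\Ss\cap\overline{B_\rho}$ and satisfies
\begin{equation*}
\int|\nabla\chi|^4\,d\Vg+\int\left(|\nS\chi|^2+1-\chi\right)d\mu\leq\varepsilon.
\end{equation*}
\end{lemma}
\begin{proof}
If~$\Ss\cap\overline{B_\rho}$ is empty, take~$\chi\equiv1$. Otherwise~$n\geq7$, and we cover this compact set by finitely many balls~$B_{r_i}(y_i)$, centered on it, with~$\sum r_i^{n-3}$ as small as we wish. Let~$\chi\coloneqq\min_i\chi_i$, where~$\chi_i\colon M\to[0,1]$ is~$r_i^{-1}$-Lipschitz, vanishes in~$B_{r_i}(y_i)$, and equals~$1$ outside~$B_{2r_i}(y_i)$. Since~$V(y_i,2r_i)\leq Cr_i^{n+1}$ and, by~\eqref{eq:dens},~$\mu(B_{2r_i}(y_i))\leq Cr_i^n$, the left-hand side is at most~$C\sum r_i^{n-3}$.
\end{proof}

\section{Intermezzo on a nonlinear Robin problem}
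\label{sec:robin}

In this section we assume~\eqref{eq:H} with~$R=30$. We divide both~$\Vg$ and~$\mu$ by~$V(1)$, without changing their names. The statements of Section~\ref{sec:prel} are unaffected, and we have
\begin{equation}
\label{eq:norm}
1\leq V(3)\leq C,\qquad\mu(B_3)\leq C,\qquad s^{n+1}\leq C\,V(s)\ \text{ for } s\leq1.
\end{equation}
We fix~$r\in(0,1/2]$ and a smooth function~$f\colon\Sr\cap B_3\to[0,1]$ such that
\begin{equation}
\label{eq:small}
\int_{B_3}|\nS f|\,d\mu\leq r^{4n+2}.
\end{equation}
We stress that the constants~$C$ will not depend on~$r$.

The parameters are chosen in the following order. First, we set
\begin{equation*}
p\coloneqq2n+2,\quad\gamma\coloneqq\frac1{n+2},\quad k\coloneqq1+\frac{2p}{\gamma},\quad K\coloneqq r^{-\frac12},\quad L\coloneqq K^{p-1},\quad\beta\coloneqq10L^3,
\end{equation*}
so that
\begin{equation}
\label{eq:param}
K^{-p}=r^{n+1},\qquad L^{-4}=r^{4n+2},\qquad\beta^{-1}\leq r^{n+1}.
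\end{equation}
Next, we let~$\chi$ be given by Lemma~\ref{lem:cutoff} with~$\rho=3$ and~$\varepsilon=\beta^{-4}$. We take a~$1$-Lipschitz function~$\eta\colon M\to[0,1]$ with~$\eta=1$ in~$B_1$ and~$\eta=0$ outside~$B_2$, and we set
\begin{equation*}
\xi\coloneqq\eta^k\chi .
\end{equation*}
Since~$\Sigma\cap\supp\xi$ is a compact subset of~$\Sr\cap B_3$, we can finally choose~$\sigma\in(0,1)$ with
\begin{equation}
\label{eq:sigma}
\sigma\left(\beta^2+\beta\,\|\nabla\chi\|_\infty^2+\sup_{\Sigma\cap\supp\xi}\left(|A|+|\nS f|\right)\right)\leq1 .
\end{equation}
The only purpose of~$\sigma$ is to make the equation below uniformly elliptic.

Consider the increasing and concave function
\begin{equation*}
Q(\tau)\coloneqq\left(\tau^{-\gamma}+K^{-\gamma}\right)^{-1/\gamma}\quad\text{for }\tau\geq1,
\end{equation*}
which satisfies
\begin{equation}
\label{eq:Q}
2^{-1/\gamma}\min\{\tau,K\}\leq Q(\tau)\leq\min\{\tau,K\},\qquad\frac{\tau Q'(\tau)}{Q(\tau)}=\frac1{1+(\tau/K)^\gamma}\in\left[\frac1{2\tau^\gamma},1\right].
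\end{equation}
For~$t\geq0$ and~$\tau=\sqrt{1+t^2}$, we define
\begin{equation*}
a(t)\coloneqq\frac{Q(\tau)^{p-1}}{\tau}+\sigma,\qquad b(t)\coloneqq(t\,a(t))',\qquad F(t)\coloneqq\int_0^ts\,a(s)\,ds .
\end{equation*}
Differentiating, we find
\begin{equation*}
\frac{b-\sigma}{a-\sigma}=\frac1{\tau^2}+\frac{t^2}{\tau^2}\,(p-1)\,\frac{\tau Q'(\tau)}{Q(\tau)}\in\left[\frac1{2\tau^\gamma},p\right].
\end{equation*}
Together with~\eqref{eq:Q}, this gives
\begin{equation}
\label{eq:ab}
\frac{a}{2\tau^\gamma}\leq b\leq p\,a,\qquad b\geq\sigma,\qquad\sigma\leq a\leq\frac L\tau+\sigma\leq2L,\qquad F(t)\geq\frac{\tau-1}{C}+\frac{\sigma t^2}{2}.
\end{equation}

Let~$\Omega\in\{\Omega_+,\Omega_-\}$, and let~$\nu$ be its outer unit normal along~$\Sr$. To a function~$\varphi$ on~$\Omega\cap B_3$ we associate
\begin{equation*}
P\coloneqq\sqrt{1+|\nabla\varphi|^2}\qquad\text{and}\qquad Z\coloneqq a(|\nabla\varphi|)\,\nabla\varphi .
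\end{equation*}
By~\eqref{eq:Q}, the field~$Z$ obeys the two bounds
\begin{equation}
\label{eq:Z}
|Z|\leq L+\sigma|\nabla\varphi|\qquad\text{and}\qquad|Z|\leq2P^{p-1}.
\end{equation}

\begin{lemma}
\label{lem:exist}
There exists~$\varphi\colon\Omega\cap B_3\to[0,1]$, smooth up to~$\Sr\cap B_3$, such that
\begin{equation}
\label{eq:robin}
\dv Z=0\quad\text{in }\Omega\cap B_3,\qquad\langle Z,\nu\rangle=\beta\,(f-\varphi)\quad\text{on }\Sr\cap B_3,
\end{equation}
and
\begin{equation}
\label{eq:rough}
\int_{\Omega\cap B_3}\left(P+\sigma P^2\right)d\Vg\leq C\beta .
\end{equation}
\end{lemma}
\begin{proof}
We minimize the convex functional
\begin{equation*}
\int_{\Omega\cap B_3}F(|\nabla\varphi|)\,d\Vg+\frac\beta2\int_{\Sr\cap B_3}(\varphi-f)^2\,d\mu
\end{equation*}
over~$W^{1,2}(\Omega\cap B_3)$. Here the trace of~$\varphi$ is defined locally near each point of~$\Sr\cap B_3$. Truncation at the levels~$0$ and~$1$ does not increase the functional, so there is a minimizing sequence with values in~$[0,1]$. By~\eqref{eq:ab} it is bounded in~$W^{1,2}$. A subsequence converges weakly, and so do its traces in~$L^2_{\mathrm{loc}}(\Sr\cap B_3)$. By lower semicontinuity the limit~$\varphi$ is a minimizer, hence a weak solution to~\eqref{eq:robin}. Comparison with the zero function, together with~\eqref{eq:norm} and~\eqref{eq:ab}, gives~\eqref{eq:rough}.

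The map~$\nabla\varphi\mapsto Z$ is smooth, and its differential has eigenvalues~$a,b\in[\sigma,2pL]$. Thus,~$\varphi$ is a bounded solution to a uniformly elliptic conormal problem with smooth data. Such solutions are locally of class~$C^{1,\alpha}$ up to the smooth part of the boundary -- see Theorem~2 in~\cite{lieberman} and Chapter~10 in~\cite{lu} -- and therefore smooth there by Schauder theory.
\end{proof}

Let~$\varphi$ be this solution. We evaluate~$a$ and~$b$ at~$|\nabla\varphi|$, and we set
\begin{equation*}
\cD\coloneqq\operatorname{tr}(\nabla Z\circ\nabla Z)\qquad\text{and}\qquad\omega\coloneqq\max\left\{\frac ab,\frac ba\right\}\geq1.
\end{equation*}
The ellipticity ratio~$\omega$ is not bounded by a dimensional constant. However, it grows slowly, and it does not enter the estimate for~$\nabla|Z|$.

\begin{lemma}
\label{lem:point}
Almost everywhere in~$\Omega\cap B_3$, we have
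\begin{gather}
\label{eq:point}
|\nabla Z|^2\leq\omega\,\cD,\qquad\big|\nabla|Z|\big|^2\leq p\,\cD,\\
\label{eq:omega}
\omega\leq p\,P^\gamma,\qquad\omega|Z|^2\leq C\left(L^2P^{\frac12}+\sigma^2P^2\right).
\end{gather}
\end{lemma}
\begin{proof}
At a given point, choose an orthonormal basis~$e_0,\dots,e_n$ with~$\nabla\varphi=|\nabla\varphi|e_0$. Then~$\langle\nabla_{e_i}Z,e_j\rangle=\lambda_j\varphi_{ij}$, where~$\lambda_0=b$ and~$\lambda_j=a$ for~$j\geq1$. Hence,
\begin{equation*}
\cD=\sum_{i,j}\lambda_i\lambda_j\varphi_{ij}^2,\qquad|\nabla Z|^2=\sum_{i,j}\lambda_j^2\varphi_{ij}^2,\qquad\big|\nabla|Z|\big|^2=\sum_i\lambda_0^2\varphi_{i0}^2\quad\text{if } Z\neq0 .
\end{equation*}
Since~$\lambda_j\leq\omega\lambda_i$ and~$\lambda_0\leq p\lambda_i$ for all~$i$ and~$j$, and~$\nabla|Z|=0$ almost everywhere in~$\{Z=0\}$, we obtain~\eqref{eq:point}.

By~\eqref{eq:ab}, we have both~$\omega\leq pP^\gamma$ and~$\omega\leq p+L/(\sigma P)$. Therefore, using~\eqref{eq:Z},
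\begin{equation*}
\omega|Z|^2\leq2\omega L^2+2\omega\sigma^2P^2\leq2pL^2P^\gamma+2p\sigma^2P^2+2L\sigma P .
\end{equation*}
As~$\gamma\leq1/2$ and~$2L\sigma P\leq L^2+\sigma^2P^2$, this proves~\eqref{eq:omega}.
\end{proof}

We now apply the Bochner formula. The boundedness of~$Q$ is used here.

\begin{lemma}
\label{lem:bochner}
We have
\begin{equation}
\label{eq:cacc}
\int_\Omega\xi^2\,\cD\,d\Vg\leq C\int_\Omega\left(\omega|\nabla\xi|^2+\xi^2\right)|Z|^2\,d\Vg+C .
\end{equation}
\end{lemma}
\begin{proof}
Since~$\dv Z=0$, commuting covariant derivatives gives
\begin{equation}
\label{eq:bochner}
\dv(\nabla_ZZ)=\cD+\Ric(Z,Z).
\end{equation}
Along~$\Sr$, write~$Z=T+J\nu$, where~$T=a\nS\varphi$ and~$J=\beta(f-\varphi)$, and let~$A(X,Y)=\langle\nabla_X\nu,Y\rangle$. As~$\Sr$ is minimal,~$\langle\nabla_\nu Z,\nu\rangle=-\dv_\Sigma Z=-\dv_\Sigma T$. Thus,
\begin{equation*}
\langle\nabla_ZZ,\nu\rangle=\langle T,\nS J\rangle-A(T,T)-J\dv_\Sigma T .
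\end{equation*}
We multiply~\eqref{eq:bochner} by~$\xi^2$ and integrate by parts, first in~$\Omega$ and then on~$\Sr$. This is allowed because~$\supp\xi$ avoids~$\Ss$, and it yields
\begin{equation}
\label{eq:reilly}
\int_\Omega\left[\xi^2\cD+\xi^2\Ric(Z,Z)+2\xi\langle\nabla_ZZ,\nabla\xi\rangle\right]d\Vg=\mathcal B,
\end{equation}
where
\begin{equation*}
\mathcal B\coloneqq\int\left[2\xi^2\langle T,\nS J\rangle-\xi^2A(T,T)+2\xi J\langle T,\nS\xi\rangle\right]d\mu .
\end{equation*}
We have~$\Ric\geq-n$ and, by~\eqref{eq:point},
\begin{equation*}
2\xi\,|\langle\nabla_ZZ,\nabla\xi\rangle|\leq\tfrac12\xi^2\cD+2\omega|Z|^2|\nabla\xi|^2 .
\end{equation*}
Hence, it remains to prove that~$\mathcal B\leq C$.

Set~$\mathsf e\coloneqq\langle T,\nS\varphi\rangle=|T|\,|\nS\varphi|=a|\nS\varphi|^2$. From~\eqref{eq:ab} we have
\begin{equation*}
\sigma|\nS\varphi|^2\leq\mathsf e,\qquad|T|^2=a\,\mathsf e\leq2L\,\mathsf e,\qquad|T|\leq L+\sigma|\nS\varphi| .
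\end{equation*}
We use these bounds and~\eqref{eq:sigma} to estimate the three terms of~$\mathcal B$ on~$\Sigma\cap\supp\xi$. For the first one,
\begin{equation}
\label{eq:b1}
\begin{split}
2\langle T,\nS J\rangle&=2\beta\langle T,\nS f\rangle-2\beta\mathsf e\\
&\leq2\beta L|\nS f|+\beta\sigma|\nS f|^2+\beta\sigma|\nS\varphi|^2-2\beta\mathsf e\leq3\beta L|\nS f|-\beta\mathsf e .
\end{split}
\end{equation}
For the second one,
\begin{equation}
\label{eq:b2}
|A(T,T)|\leq L|A||T|+\sigma|A|\,\mathsf e\leq|A|^2+\tfrac14L^2|T|^2+\mathsf e\leq|A|^2+2L^3\mathsf e .
\end{equation}
For the third one, we claim that~$aJ^2\leq8L^3$. If~$\sigma|\nabla\varphi|\leq L$, this follows from~$a\leq2L$ and~$|J|\leq|Z|\leq2L$. If~$\sigma|\nabla\varphi|>L$, then~$a\leq2\sigma$, and~$|J|\leq\beta$ gives~$aJ^2\leq2\sigma\beta^2\leq2$. As a result,
\begin{equation}
\label{eq:b3}
2\xi\,|J|\,|T|\,|\nS\xi|\leq|\nS\xi|^2+\xi^2aJ^2\mathsf e\leq|\nS\xi|^2+8L^3\xi^2\mathsf e .
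\end{equation}
Since~$\beta=10L^3$, the terms containing~$\mathsf e$ in~\eqref{eq:b1}--\eqref{eq:b3} cancel, and we are left with
\begin{equation*}
\mathcal B\leq30L^4\int_{B_3}|\nS f|\,d\mu+\int\left(\xi^2|A|^2+|\nS\xi|^2\right)d\mu .
\end{equation*}
The first term is at most~$30$, by~\eqref{eq:small} and~\eqref{eq:param}. By~\eqref{eq:stab}, the second is at most $\int(2|\nS\xi|^2+n\xi^2)\,d\mu$, which is bounded by~$C$ thanks to~\eqref{eq:norm} and the choice of~$\chi$.
\end{proof}

Combining Lemma~\ref{lem:bochner} with the equation, we obtain an estimate in which none of~$K$,~$\beta$ and~$\sigma$ affects the constant.

\begin{proposition}
\label{prop:key}
The solution~$\varphi$ satisfies
\begin{equation}
\label{eq:key}
\int_{\Omega\cap B_1}\chi\,Q(P)^{p-1}|\nabla\varphi|\,d\Vg\leq C\qquad\text{and}\qquad\beta\int_{B_1}\chi\,|f-\varphi|\,d\mu\leq C .
\end{equation}
\end{proposition}
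\begin{proof}
We set
\begin{equation*}
h\coloneqq\xi|Z|\qquad\text{and}\qquad G\coloneqq1+\int_\Omega\eta^{2k-2}\chi^2P^\gamma|Z|^2\,d\Vg .
\end{equation*}
Since~$\varphi$ is smooth on the compact set~$\overline\Omega\cap\supp\xi$, the number~$G$ is finite and~$h$ extends to a function in~$C_c^{0,1}(B_3)$. Our goal is to show that~$G\leq C$.

We first dispose of the cut-off near the singular set. By~\eqref{eq:omega}, the Cauchy--Schwarz inequality,~\eqref{eq:rough}, and the choices of~$\chi$ and~$\sigma$, we have
\begin{equation*}
\int_{\Omega\cap B_3}\omega|Z|^2|\nabla\chi|^2\,d\Vg\leq CL^2\beta^{\frac12}\left(\int|\nabla\chi|^4\,d\Vg\right)^{\!\frac12}+C\sigma\beta\,\|\nabla\chi\|_\infty^2\leq C .
\end{equation*}
As~$|\nabla\xi|\leq k\eta^{k-1}\chi+\eta^k|\nabla\chi|$ and~$\omega\leq pP^\gamma$, it follows that
\begin{equation}
\label{eq:I}
\int_\Omega\left(\omega|\nabla\xi|^2+\xi^2\right)|Z|^2\,d\Vg\leq CG .
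\end{equation}
From~\eqref{eq:point},~\eqref{eq:cacc} and~\eqref{eq:I} we deduce that~$\int_\Omega(|\nabla h|^2+h^2)\,d\Vg\leq CG$. Applying~\eqref{eq:trace} to~$h$, and~\eqref{eq:sob} in~$B_3$ to~$h^2$, we get
\begin{equation}
\label{eq:h}
\int h\,d\mu\leq C\sqrt G\qquad\text{and}\qquad\left(\int_\Omega h^{\frac{2n+2}{n}}\,d\Vg\right)^{\!\frac n{n+1}}\leq CG .
\end{equation}

Next, we test~\eqref{eq:robin} with~$\xi\varphi$. Recalling that~$0\leq\varphi\leq1$, and using~\eqref{eq:I}--\eqref{eq:h}, we obtain
\begin{equation*}
\int_\Omega h|\nabla\varphi|\,d\Vg=\int\xi\varphi\langle Z,\nu\rangle\,d\mu-\int_\Omega\varphi\langle Z,\nabla\xi\rangle\,d\Vg\leq\int h\,d\mu+\int_\Omega|Z||\nabla\xi|\,d\Vg\leq C\sqrt G .
\end{equation*}
Since~$P\leq1+|\nabla\varphi|$, this implies
\begin{equation}
\label{eq:hP}
\int_\Omega hP\,d\Vg\leq C\sqrt G .
\end{equation}
Our choice of~$\gamma$ gives~$\frac{2-2\gamma}{1-2\gamma}=\frac{2n+2}{n}$. Therefore, H\"older's inequality and~\eqref{eq:h}--\eqref{eq:hP} yield
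\begin{equation}
\label{eq:gain}
\int_\Omega h^2P^{2\gamma}\,d\Vg\leq\left(\int_\Omega hP\,d\Vg\right)^{\!2\gamma}\left(\int_\Omega h^{\frac{2n+2}{n}}\,d\Vg\right)^{\!1-2\gamma}\leq C_\ast\,G^{\gamma}G^{1-\gamma}=C_\ast G,
\end{equation}
with~$C_\ast=C_\ast(n)$.

The left-hand side of~\eqref{eq:gain} contains a higher power of~$P$ than~$G$ does, and this closes the estimate. Let~$\theta\coloneqq1/(2C_\ast)$. Where~$\theta\eta^2P^\gamma\geq1$, the integrand in the definition of~$G$ is at most~$\theta h^2P^{2\gamma}$. Where~$0<\theta\eta^2P^\gamma<1$, the second bound in~\eqref{eq:Z} shows that it is at most
\begin{equation*}
4\eta^{2k-2}P^{2p}\leq4\,\theta^{-\frac{2p}\gamma}\eta^{2k-2-\frac{4p}\gamma}=4\,\theta^{-\frac{2p}\gamma}.
\end{equation*}
Hence~$G\leq\frac12G+C$, that is,~$G\leq C$.

Finally,~$\xi=\chi$ in~$B_1$. There we have~$hP\geq\chi\,Q(P)^{p-1}|\nabla\varphi|$ in~$\Omega$, and~$h\geq\beta\chi|f-\varphi|$ on~$\Sr$. Thus,~\eqref{eq:key} follows from~\eqref{eq:h}--\eqref{eq:hP}.
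\end{proof}

\section{Proof of the main results}
\label{sec:proof}

We first glue together the extensions constructed on the two sides of~$\Sigma$.

\begin{lemma}
\label{lem:osc}
For every~$\varepsilon>0$ there exist~$\Lambda_0\geq60$ and~$\delta>0$, depending only on~$n$ and~$\varepsilon$, with the following property. Suppose that~\eqref{eq:H} holds for the pair~$(y,\Lambda_0s)$, and let~$f\colon\Sr\cap B_{\Lambda_0s}(y)\to[0,1]$ be locally Lipschitz. Then,
\begin{equation*}
\inf_{m\in\R}\fint_{B_s(y)}|f-m|\,d\mu>\varepsilon\qquad\text{implies}\qquad\int_{B_{\Lambda_0s}(y)}|\nS f|\,d\mu\geq\delta\,\frac{\mu(B_s(y))}{s}.
\end{equation*}
\end{lemma}
\begin{proof}
We claim that, in the setting of Section~\ref{sec:robin}, assumption~\eqref{eq:small} implies
\begin{equation}
\label{eq:claim}
\inf_{m\in\R}\fint_{B_r}|f-m|\,d\mu\leq C_0\sqrt r,\qquad\text{with } C_0=C_0(n).
\end{equation}
Let~$\varphi_\pm$ be the solutions given by Lemma~\ref{lem:exist} in~$\Omega_\pm$. We split the domain according to whether~$P\leq K$ or~$P>K$. In the second region~$Q(P)\geq K/C$, so~\eqref{eq:key},~\eqref{eq:param} and~\eqref{eq:norm} give
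\begin{equation}
\label{eq:morrey}
\int_{\Omega_\pm\cap B_{2r}}\chi|\nabla\varphi_\pm|\,d\Vg\leq K\,V(2r)+CK^{1-p}=K\left(V(2r)+Cr^{n+1}\right)\leq\frac{C\,V(r)}{\sqrt r}.
\end{equation}
Let~$w_\pm$ be Lipschitz functions on~$M$ that agree with~$\xi\varphi_\pm$ in~$\Omega_\pm\cap B_3$. By~\eqref{eq:key} and the choice of~$\chi$, we have
\begin{equation}
\label{eq:close}
\int_{B_1}|f-w_\pm|\,d\mu+\int_{B_1}|\nabla\chi|\,d\Vg\leq\frac C\beta\leq C\,V(r).
\end{equation}
The function~$w\coloneqq w_+\mathbf 1_{\Omega_+}+w_-\mathbf 1_{\Omega_-}$ has bounded variation in~$B_1$, and~\eqref{eq:morrey}--\eqref{eq:close} yield
\begin{equation*}
|Dw|(B_{2r})=\sum_\pm\int_{\Omega_\pm\cap B_{2r}}|\nabla w_\pm|\,d\Vg+\int_{B_{2r}}|w_+-w_-|\,d\mu\leq\frac{C\,V(r)}{\sqrt r}.
\end{equation*}
Let~$m$ be the mean value of~$w$ in~$B_{2r}$. We apply~\eqref{eq:trace} to~$\zeta\,(w_+-m)$, where~$\zeta$ is an~$r^{-1}$-Lipschitz cut-off function between~$B_r$ and~$B_{2r}$, and then we use~\eqref{eq:ambient}. This gives
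\begin{equation*}
\int_{B_r}|w_+-m|\,d\mu\leq|Dw|(B_{2r})+\frac1r\int_{B_{2r}}|w-m|\,d\Vg\leq C\,|Dw|(B_{2r})\leq\frac{C\,V(r)}{\sqrt r}.
\end{equation*}
Together with~\eqref{eq:close} and the lower bound in~\eqref{eq:dens}, this proves~\eqref{eq:claim}.

A locally Lipschitz function on~$\Sr\cap B_3$, with values in~$[0,1]$ and integrable gradient, is a limit in~$W^{1,1}$ of smooth functions with values in~$[0,1]$. Hence,~\eqref{eq:claim} also holds for such functions, provided that the inequality in~\eqref{eq:small} is strict.

Now choose~$r\in(0,1/2]$ with~$C_0\sqrt r\leq\varepsilon$, and set~$\Lambda_0\coloneqq30/r$. We apply the claim with origin~$y$, after rescaling the metric so that the length~$\ell\coloneqq s/r$ becomes~$1$. If the mean oscillation of~$f$ in~$B_s(y)$ exceeds~$\varepsilon$, we conclude that, in the original scale and for the original measures,
\begin{equation*}
\int_{B_{3\ell}(y)}|\nS f|\,d\mu\geq r^{4n+2}\,\frac{V(y,\ell)}{\ell^2}\geq r^{4n+4}\,\frac{V(y,s)}{s^2}\geq\frac{r^{4n+4}}{C}\,\frac{\mu(B_s(y))}{s},
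\end{equation*}
where we used~\eqref{eq:dens} in the last step.
\end{proof}

We can now prove the Poincar\'e inequality.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By~\eqref{eq:bishop} and~\eqref{eq:dens}, there exists~$C_1=C_1(n)\geq1$ such that, for all~$r\leq R/40$ and~$y\in\Sigma\cap B_r$,
\begin{equation}
\label{eq:doub}
\mu(B_t(y))\leq C_1\left(\frac ts\right)^{\!n}\mu(B_s(y))\ \text{ for } s\leq t\leq\frac R{20},\qquad\mu(B_r)\leq\mu(B_{2r}(y))\leq C_1\mu(B_r).
\end{equation}
Set~$\alpha_0\coloneqq(2^{n+1}C_1)^{-1}$, and let~$\Lambda_0$ and~$\delta$ be given by Lemma~\ref{lem:osc} with~$\varepsilon=\alpha_0/2$. We take~$\Lambda\coloneqq200\Lambda_0$ and~$r\coloneqq R/\Lambda$.

Let~$m$ be a median of~$f$ in~$B_r$ with respect to~$\mu$. Fix~$t>m$, and consider the set~$U\coloneqq\{x\in\Sr\cap B_R : f(x)>t\}$, which is open in~$\Sigma$. For~$y\in U\cap B_r$, define
\begin{equation*}
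\alpha(s)\coloneqq\frac{\mu(B_s(y)\setminus U)}{\mu(B_s(y))}.
\end{equation*}
We have~$\alpha(2r)\geq1/(2C_1)\geq\alpha_0$, while~$\alpha(s)=0$ for small~$s$. Halving the radius repeatedly, we find~$s_y\in(0,2r]$ with~$\alpha(s_y)\geq\alpha_0>\alpha(s_y/2)$. By~\eqref{eq:doub}, we also have
\begin{equation*}
1-\alpha(s_y)\geq\frac{1-\alpha(s_y/2)}{2^nC_1}\geq\alpha_0 .
\end{equation*}
Consequently,
\begin{equation}
\label{eq:stop}
\inf_{m'\in\R}\fint_{B_{s_y}(y)}|\mathbf 1_U-m'|\,d\mu\geq\alpha_0 .
\end{equation}
By the Vitali covering lemma, there are at most countably many points~$y_j\in U\cap B_r$, with radii~$s_j\coloneqq s_{y_j}$, such that the balls~$B_{\Lambda_0s_j}(y_j)\subset B_R$ are disjoint and the balls~$B_{5\Lambda_0s_j}(y_j)$ cover~$U\cap B_r$. We write~$\mu_j\coloneqq\mu(B_{s_j}(y_j))$.

The functions~$f_i\coloneqq\min\{1,i(f-t)_+\}$ converge boundedly to~$\mathbf 1_U$ as~$i\to+\infty$. By~\eqref{eq:stop}, Lemma~\ref{lem:osc} applies to~$f_i$ in any finite number of the balls~$B_{s_j}(y_j)$, once~$i$ is large. Summing over these balls, letting~$i\to+\infty$, and then exhausting the family, we obtain
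\begin{equation}
\label{eq:box}
\delta\sum_j\frac{\mu_j}{s_j}\leq\mathcal P(t)\coloneqq\liminf_{i\to+\infty}\ i\int_{B_R\cap\{t<f<t+1/i\}}|\nS f|\,d\mu .
\end{equation}
Since~$5\Lambda_0s_j\leq R/20$, estimate~\eqref{eq:doub} gives~$\mu(B_{5\Lambda_0s_j}(y_j))\leq C\mu_j$, as well as~$\mu(B_r)\leq C(r/s_j)^n\mu_j$. Hence, by~\eqref{eq:box},
\begin{equation*}
\mu(U\cap B_r)^{\frac{n-1}n}\leq C\sum_j\mu_j^{\frac{n-1}n}\leq\frac{Cr}{\mu(B_r)^{1/n}}\sum_j\frac{\mu_j}{s_j}\leq\frac{Cr}{\mu(B_r)^{1/n}}\,\mathcal P(t).
\end{equation*}
Fatou's lemma and Fubini's theorem show that~$\int_\R\mathcal P(t)\,dt\leq\int_{B_R}|\nS f|\,d\mu$. Therefore, by Minkowski's integral inequality,
\begin{equation*}
\left(\int_{B_r}(f-m)_+^{\frac n{n-1}}\,d\mu\right)^{\!\frac{n-1}n}\leq\int_m^{+\infty}\mu(\{f>t\}\cap B_r)^{\frac{n-1}n}\,dt\leq\frac{Cr}{\mu(B_r)^{1/n}}\int_{B_R}|\nS f|\,d\mu .
\end{equation*}
The same argument applies to~$-f$. We add the two estimates and divide by~$\mu(B_r)^{\frac{n-1}n}$. Since~$r/\mu(B_r)\leq Cq(r)\leq Cq(R)$ by~\eqref{eq:dens} and~\eqref{eq:bishop}, we arrive at~\eqref{eq:main}.
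\end{proof}

The Harnack inequality follows from Moser's iteration, in the form given in~\cite{bg}.

\begin{proof}[Proof of Theorem~\ref{th:harnack}]
Let~$\Lambda_1\coloneqq60\Lambda$ and~$n'\coloneqq\frac n{n-1}$. We rescale so that~$r=1$, and we divide the measures by~$V(1)$. Then~$1/C\leq\mu(B_1)\leq\mu(B_{6\Lambda})\leq C$. Theorem~\ref{th:main}, applied in~$B_{3\Lambda}$, gives
\begin{equation}
\label{eq:sobS}
\|h\|_{L^{n'}(\mu)}\leq C\int\left(|\nS h|+|h|\right)d\mu
\end{equation}
for every locally Lipschitz function~$h$ on~$\Sr$ that vanishes outside~$B_3$.

We may assume that~$u$ lies between two positive constants. Indeed, we can replace it by the weak supersolution~$\min\{u+\varepsilon,1/\varepsilon\}$, or by~$u+\varepsilon$ in the bounded harmonic case, and let~$\varepsilon\to0$ at the end. Testing with~$\zeta^2u^{\alpha-1}$, we obtain
\begin{equation}
\label{eq:caccS}
\int\zeta^2u^{\alpha-2}|\nS u|^2\,d\mu\leq\frac4{(1-\alpha)^2}\int u^\alpha|\nS\zeta|^2\,d\mu
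\end{equation}
for all~$\alpha<1$, and for all~$\alpha\neq1$ if~$u$ is harmonic. At first~$\zeta\in C^{0,1}_c(B_R)$ has to vanish near~$\Ss$, but Lemma~\ref{lem:cutoff} and Fatou's lemma remove this restriction.

Taking~$\alpha=0$ in~\eqref{eq:caccS}, with a cut-off between~$B_{3\Lambda}$ and~$B_{6\Lambda}$, and applying Theorem~\ref{th:main} to~$\log u$, we find~$m\in\R$ such that
\begin{equation}
\label{eq:log}
\int_{B_3}|\log u-m|\,d\mu\leq C .
\end{equation}
Moreover,~\eqref{eq:sobS} with~$h=\zeta^2u^\alpha$ and~\eqref{eq:caccS} give
\begin{equation}
\label{eq:step}
\|u^\alpha\|_{L^{n'}(B_s)}\leq\frac{C}{t-s}\int_{B_t}u^\alpha\,d\mu\quad\text{for } 1\leq s<t\leq3,
\end{equation}
for all~$\alpha\leq1/n'$, and also for all~$\alpha\geq2$ if~$u$ is harmonic. We iterate~\eqref{eq:step} along the negative exponents and along the exponents~$(n')^{-j}$,~$j\geq1$, using H\"older's inequality for the intermediate values. It follows that both pairs~$(w,\bar\alpha)=(e^m/u,\infty)$ and~$(w,\bar\alpha)=(e^{-m}u,1)$ satisfy
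\begin{equation}
\label{eq:rh}
\|w\|_{L^{\bar\alpha}(B_s)}\leq\left(\frac C{(t-s)^{2n}}\int_{B_t}w^\alpha\,d\mu\right)^{\!\frac1\alpha}\quad\text{for } 2\leq s<t\leq3\text{ and } 0<\alpha\leq\tfrac12 .
\end{equation}
By~\eqref{eq:log}, they also satisfy~$\mu(B_3\cap\{\log w>\ell\})\leq C/\ell$ for all~$\ell>0$. The lemma of Bombieri \& Giusti -- see Lemma~2.2.6 in~\cite{sc} -- states that this bound and~\eqref{eq:rh} imply~$\|w\|_{L^{\bar\alpha}(B_2)}\leq C$. Therefore,
\begin{equation}
\label{eq:wh2}
\int_{B_2}u\,d\mu\leq Ce^m\leq C\inf_{\Sr\cap B_2}u,
\end{equation}
which yields~\eqref{eq:wh}.

If~$u$ is bounded and harmonic, iterating~\eqref{eq:step} from~$\alpha=2$ gives, for~$1\leq s<t\leq2$,
\begin{equation*}
\sup_{\Sr\cap B_s}u\leq\left(\frac{C}{(t-s)^{n}}\int_{B_t}u^2\,d\mu\right)^{\!\frac12}\leq\frac12\sup_{\Sr\cap B_t}u+\frac{C}{(t-s)^{n}}\int_{B_2}u\,d\mu .
\end{equation*}
Iterating in the radii, we get~$\sup_{\Sr\cap B_1}u\leq C\int_{B_2}u\,d\mu$, and we conclude by~\eqref{eq:wh2}.
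\end{proof}

We turn to the corollaries. The first proof is the usual derivation of quasiconvexity from a Poincar\'e inequality, due to Semmes -- see~\cite{hk}.

\begin{proof}[Proof of Corollary~\ref{cor:chord}]
Let~$\Lambda_2\coloneqq80\Lambda$ and~$\rho\coloneqq d(y,z)>0$. Denote by~$d_\Sigma\in[0,+\infty]$ the length distance of~$\Sr\cap B_R$. For~$\ell>0$, the function~$f\coloneqq\min\{d_\Sigma(y,\cdot),\ell\}$ is locally Lipschitz, with~$|\nS f|\leq1$. Let~$f_{x,s}$ be its mean value in~$B_s(x)$. By Theorem~\ref{th:main} and~\eqref{eq:dens},
\begin{equation*}
\fint_{B_s(x)}|f-f_{x,s}|\,d\mu\leq Cs\quad\text{for } x\in\{y,z\}\text{ and } s\leq2\rho .
\end{equation*}
Since~$\mu$ is doubling, we get~$|f_{x,s/2}-f_{x,s}|\leq Cs$. Summing over dyadic radii and using the continuity of~$f$ at~$x$, we deduce that~$|f(x)-f_{x,s}|\leq Cs$. The balls~$B_\rho(z)\subset B_{2\rho}(y)$ have comparable measures, so we also have~$|f_{z,\rho}-f_{y,2\rho}|\leq C\rho$. Hence~$f(z)=|f(z)-f(y)|\leq C\rho$, and we let~$\ell\to+\infty$.
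\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Assumption~\eqref{eq:H} now holds for every center in~$\Sigma$ and every radius. Thus,~$(i)$ follows from Corollary~\ref{cor:chord}. For~$(ii)$, we apply Theorem~\ref{th:harnack} to~$u-\inf u+\varepsilon$, and we let~$R\to+\infty$ and then~$\varepsilon\to0$.

In case~$(iii)$,~$\Sigma$ is a complete, connected manifold. By~$(i)$,~\eqref{eq:bishop} and~\eqref{eq:dens}, its intrinsic ball with center~$x$ and radius~$s$ has measure comparable to~$V(x,s)/s$. Hence,~$\Sigma$ is doubling and, by Theorem~\ref{th:main}, it supports a weak~$L^1$ Poincar\'e inequality on intrinsic balls. On a doubling manifold, this implies the scale-invariant~$L^2$ Poincar\'e inequality~\cite{hk}. By the theorem of Grigor'yan and Saloff-Coste~\cite{grigoryan,sc}, the latter and the doubling property imply two-sided Gaussian bounds for the heat kernel, with constants depending only on the doubling and Poincar\'e constants. In view of~$(i)$, these are the bounds in the statement. Finally,~$\Sigma$ is parabolic if and only if~$\int_1^{+\infty}H_t(o,o)\,dt=+\infty$, and the substitution~$t=s^2$ gives the last assertion.
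\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
The subgraph of~$u$ is calibrated, so it minimizes the perimeter in~$M=N\times\R$, where~$\Ric\geq0$. Set~$W\coloneqq\sqrt{1+|\nabla u|^2}$. The Jacobi equation for the vertical component of the normal reads
\begin{equation*}
\Delta_\Sigma W^{-1}=-\left(|A|^2+\Ric(\nu,\nu)\right)W^{-1}\leq0 .
\end{equation*}
Let~$o\coloneqq(x_0,u(x_0))$ and~$\rho\coloneqq R+h_R$. The graph over~$B_R^N(x_0)$ lies in~$B_\rho$, whence $\int_{B_\rho}W^{-1}d\mu\geq V_N(R)$. On the other hand,~$\mu(B_\rho)\leq CV(\rho)/\rho\leq CV_N(\rho)$ by~\eqref{eq:dens}. The first inequality now follows from~\eqref{eq:wh} in~$B_\rho$, and the second from the Bishop--Gromov theorem.
\end{proof}

\section{Optimality of Theorem~\ref{th:main}}
\label{sec:ex}

The exponent~$\frac n{n-1}$ in~\eqref{eq:main} cannot be raised even for a hyperplane in~$\R^{n+1}$. The factor~$q(R)$ has the right order also when the volume growth is not Euclidean. Indeed, take the flat product~$\R^j\times\mathbb T^{n+1-j}$ with~$j\geq2$, the set~$E=\{x_1<0\}$, and~$f=x_2$. Then both sides of~\eqref{eq:main} are comparable to~$R$.

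We now discuss the assumptions. The first example shows that the curvature bound cannot be replaced by its consequences~\eqref{eq:bishop}--\eqref{eq:ambient}, and that the restriction on the scale in~\eqref{eq:H} is necessary.

\begin{example}
Let~$\psi\in C_c^\infty(\R)$ satisfy~$0\leq\psi\leq1$ and~$\psi=1$ in~$[-\pi/2,\pi/2]$. On~$\R^2$, consider the metric
\begin{equation*}
g_0\coloneqq w^2dx^2+dy^2,\qquad w(x,y)\coloneqq1+\psi(x)\left(\sqrt{1+y^2}-1\right).
\end{equation*}
Its Gaussian curvature~$-w_{yy}/w$ lies in~$[-1,0]$. In the coordinates~$X\coloneqq\int_0^xw(s,y)\,ds$ and~$y$, we have~$g_0=(dX-\vartheta\,dy)^2+dy^2$ with~$|\vartheta|\leq\int_\R\psi$. Therefore,~$M\coloneqq(\R^2,g_0)\times\R^{n-1}$ has bounded curvature and is bi-Lipschitz equivalent to~$\R^{n+1}$.

Set~$h\coloneqq y\sin x$ for~$|x|\leq\pi/2$, and~$h\coloneqq y\operatorname{sgn}x$ otherwise. The locally Lipschitz field~$Y\coloneqq w^{-1}(h_y\partial_x-h_x\partial_y)$ is divergence-free. It has unit length for~$|x|\geq\pi/2$, while
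\begin{equation*}
|Y|^2=\sin^2x+\frac{y^2}{1+y^2}\cos^2x\leq1\quad\text{for }|x|\leq\frac\pi2 .
\end{equation*}
Moreover,~$Y$ is the outer unit normal of~$E\coloneqq\{|x|<\pi/2\}$ along its boundary. By the divergence theorem,~$E$ minimizes the perimeter in~$M$. Yet~$\Sigma$ has two components, and the characteristic function of one of them violates~\eqref{eq:main} for large~$R$, whatever~$C$ and~$\Lambda$ are.
\end{example}

The second example shows that~$\Sigma$ has to be the boundary of a minimizing set.

\begin{example}
The boundary of a slab in~$\R^{n+1}$ is totally geodesic and stable. It is disconnected, so it violates~\eqref{eq:main} for large~$R$.

Next, in the flat manifold~$(\R/\mathbb Z)\times\R\times\R^{n-1}$, consider
\begin{equation*}
\Sigma_\varepsilon\coloneqq\left\{(t\bmod1,\,\varepsilon t,\,z) : t\in\R,\ z\in\R^{n-1}\right\},\qquad\varepsilon>0 .
\end{equation*}
This hypersurface is connected, properly embedded, and calibrated by a parallel form. Thus, it minimizes the mass as a current of multiplicity one, but it is not the boundary of a set. For~$R<1/2$, the intersection~$\Sigma_\varepsilon\cap B_R$ is a union of parallel discs, and more than one of them meets~$B_{R/\Lambda}$ as soon as~$\varepsilon<R/\Lambda$. Hence,~\eqref{eq:main} fails for~$\Sigma_\varepsilon$ as well.
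\end{example}

\end{document}
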